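\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}[thm]{Definition}
\newcounter{cl}[thm]
\newtheorem{claim}[cl]{Claim}
\newcommand{\thistheoremname}{}
\newtheorem*{genericthm}{\thistheoremname}
\newenvironment{namedthm}[1]
  {\renewcommand{\thistheoremname}{#1}\begin{genericthm}}{\end{genericthm}}

\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\lh}{\operatorname{lh}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\PI}{\boldsymbol\Pi}
\newcommand{\SIGMA}{\boldsymbol\Sigma}
\newcommand{\Q}{\mathcal{Q}}
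\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\res}{{\upharpoonright}}

\title[Mice from Turing determinacy]{Mice with finitely many Woodin cardinals from Turing determinacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

M\"uller, Schindler and Woodin obtained an $\omega_1$-iterable $M_n^\#$ from $\PI^1_n$ determinacy, $\Pi^1_{n+1}$ determinacy, and the absence of $\SIGMA^1_{n+2}$-definable $\omega_1$-sequences of distinct reals. We show that Turing determinacy suffices in both places, and for even $n$ we also weaken the third hypothesis. Consequently Turing determinacy and determinacy are equivalent for each class $\PI^1_{n+1}$.

For $n=0$ we remove the third hypothesis over second-order arithmetic. This proves Woodin's conjecture that Harrington's theorem on analytic determinacy and $0^\#$ is a theorem of second-order arithmetic.

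\tableofcontents

\section*{Preface}

Martin \cite{Ma68} observed that a determined set of reals which is closed under Turing equivalence either contains a cone or misses one. This property, Turing determinacy, looks much weaker than determinacy. For analytic sets the two are nevertheless equivalent: Harrington \cite{Ha78} derived $0^\#$ from $\Pi^1_1$ Turing determinacy, and Martin \cite{Ma70} derived $\Pi^1_1$ determinacy from $0^\#$. In unpublished work Woodin proved the equivalence for the sets in $L(\mathbb R)$ taken together, and the analogous statement for the projective sets taken together is also attributed to him.

Higher in the projective hierarchy the role of $0^\#$ is played by $M_n^\#$. Neeman and Woodin showed that an $\omega_1$-iterable $M_n^\#$ yields $\PI^1_n$ and $\Pi^1_{n+1}$ determinacy (see \cite{Ne02}). The converse is due to Woodin and appears in M\"uller--Schindler--Woodin \cite[Theorem 3.14]{MSW}, under an additional hypothesis:
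\begin{itemize}
\item[$(*)_n$] No $\omega_1$-sequence of distinct reals is $\SIGMA^1_{n+2}$-definable.
\end{itemize}
They conjectured that $(*)_n$ can be dropped. Zhu \cite{Zh16} confirmed this for odd $n$, the case $n=1$ being due to Woodin \cite{StW16}.

For $n=0$ no additional hypothesis is needed in $\ZFC$, but the known proofs use the existence of $\omega_2$. In second-order arithmetic, $(*)_0$ makes every $L[x]$ a model of $\ZFC$, so that these proofs apply. Woodin conjectured that nothing of the kind is necessary (see \cite{CS15}). Cheng and Schindler \cite{CS15} showed that the principle through which the known proofs pass does not imply the existence of $0^\#$ even in third-order arithmetic. Manthe \cite{Man26}, who lists the conjecture as open, showed that the determinacy of the game on which those proofs rest is insufficient in second-order arithmetic.

\section*{Overview}

We replace $(*)_n$ by the following statement.
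\begin{itemize}
\item[$(\dagger)_n$] Every real lies in a $\SIGMA^1_{n+2}$-correct transitive model (possibly $V$) of $\ZFC$ + ``$M_{n-1}^\#(a)$ exists and is fully iterable for every set $a$''.
\end{itemize}
For even $n\ge2$ and under $\PI^1_n$ determinacy, $(*)_n$ implies $(\dagger)_n$, by Claims 1 and 2 in the proof of \cite[Theorem 3.20]{MSW}. The converse fails: $M_n(x)$ satisfies $(\dagger)_n$ and has a $\Delta^1_{n+2}(x)$ wellorder of its reals \cite{St95}.

\begin{namedthm}{Theorem \ref{thm:main}}
Let $n\geq1$. Assume $\PI^1_n$ Turing determinacy and $\Pi^1_{n+1}$ Turing determinacy. If $n$ is even, assume $(\dagger)_n$. Then $M_n^\#$ exists and is $\omega_1$-iterable.
\end{namedthm}

The boldface form needs no additional hypothesis.

\begin{namedthm}{Corollary \ref{cor:main}}
For every $n\ge 0$, $\PI^1_{n+1}$ Turing determinacy is equivalent to $\PI^1_{n+1}$ determinacy, and to the existence of an $\omega_1$-iterable $M_n^\#(x)$ for all reals $x$.
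\end{namedthm}

The case $n=1$ is implicit in \cite{KS85,St96,StW16}, and for odd $n\ge3$ we only have to adapt one lemma of \cite{MSW} and quote Zhu's theorem. The main work is at the even levels. There the proof in \cite{MSW} uses Moschovakis' Coding Lemma, whose games are not Turing invariant, and we give a different argument.

Our second theorem settles Woodin's conjecture.

\begin{namedthm}{Theorem \ref{thm:Z2}}
Second-order arithmetic proves that $\Pi^1_1$ Turing determinacy implies the existence of $0^\#$.
\end{namedthm}

We have not been able to eliminate $(\dagger)_n$ from Theorem \ref{thm:main}. So the conjecture of \cite{MSW} remains open for even $n\geq2$.

\subsection*{Outline}
Section \ref{sec:intro} collects the background. Section \ref{sec:model} produces a model with $n$ Woodin cardinals and settles the odd levels. Section \ref{sec:even} treats the even levels. Section \ref{sec:Z2} proves Theorem \ref{thm:Z2}; it uses no inner model theory and can be read on its own. Section \ref{sec:concl} completes the induction. Numbered references to \cite{MSW} follow the arXiv version of February 2019.

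\section{Introduction}\label{sec:intro}

\subsection{Turing Determinacy}
The \emph{cone} with base $x$ is $\{z \mid z\geq_T x\}$. A set of reals is \emph{cofinal} if it meets every cone. \emph{$\Gamma$ Turing determinacy} says that every Turing invariant set in $\Gamma$ contains or is disjoint from a cone. It is the same statement for $\Gamma$ and for its dual.

In Sections \ref{sec:intro}--\ref{sec:even} we work in $\ZFC$, fix $n\geq1$, put $k=n-1$, and assume that $M_k^\#(x)$ exists and is $\omega_1$-iterable for every real $x$. In particular $\PI^1_n$ determinacy holds. All arguments relativize to a real.

\subsection{Inner Model Theory}
We follow the conventions of \cite{St10} and \cite{MSW} and suppress fine structural degrees. Trees are normal. ``Iterable'' without qualification means $\omega_1$-iterable in $V$. We write $o(N)$ for the height of $N$, and $N\|\xi$ for $N|\xi$ without its top extender.

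Structures over which we build mice are identified with transitive self-wellordered sets. We write $M(a)$ for $M_k(a)$. For a real $x$, $\delta_x$ is the least Woodin cardinal of $M(x)$, or the least $x$-indiscernible if $k=0$. Let $S(a)$ be the stack of all sound, $k$-small, iterable $a$-premice projecting to $a$. This is $M(a)$ cut at the successor of $|a|$.

The next fact is obtained from fully backgrounded constructions, as in \cite[Lemma 2.19]{MSW}.

\begin{fact}\label{f:stack}
Let $k\geq1$, let $\delta$ be the least Woodin cardinal of $M(a)$ above $a$, and let $W$ be $M(a)$ or an extension of $M(a)$ by a forcing of size less than $\delta$. Then $S(b)\in W$ for all $b\in W$ of size less than $\delta$, and $b\mapsto S(b)$ is definable over $W$.
\end{fact}

The following is a consequence of \cite[Lemma 1.17]{MSW}, by induction on $j$.

\begin{fact}\label{f:corr}
A transitive model of $\ZFC^-$ which contains the true $M_j^\#(x)$ for each of its reals $x$ is $\SIGMA^1_{j+2}$-correct.
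\end{fact}

A \emph{limit premouse} is a passive premouse without a largest cardinal, for example a common part model $\M(\T)$. Let $R$ be a limit premouse of height $\delta$. A \emph{$\Q$-structure for $R$} is a $\delta$-sound premouse $Q\unrhd R$ with cutpoint $\delta$ which is the first of its own levels over which $\delta$ is not definably Woodin, in the sense of \cite[Definition 2.7]{MSW}. At most one $\Q$-structure for $R$ is $k$-small and iterable above $\delta$. We call it $\Q(R)$, and we put $\Q(\T)=\Q(\M(\T))$.

If $\Q(R)$ exists, then it is a level of $S(R)$, up to reorganization. Otherwise $\delta$ is Woodin in $M(R)$, and $M(R)$ adds no bounded subsets of $\delta$ to $R$.

\begin{definition}
An $n$-small premouse $N$ is \emph{plain} if for every $\eta\le o(N)$ there is an $\eta$-sound initial segment of $N$ over which $\eta$ is not definably Woodin. A putative tree $\T$ is \emph{guided} if for every limit $\lambda<\lh(\T)$, $\Q(\T\res\lambda)$ exists and is an initial segment of $\M^\T_\lambda$.
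\end{definition}

For example, an $n$-small passive model of $\ZFC^-$ with a largest cardinal and no Woodin cardinal is plain. For the next fact see \cite[\S6]{St10} and \cite[Lemmas 2.6 and 2.11]{MSW}.

\begin{fact}\label{f:branch}
Let $\T$ be a tree of limit length on a plain premouse. For every cofinal wellfounded branch $b$, some initial segment $\Q(b,\T)$ of $\M_b^\T$ is a $\Q$-structure for $\M(\T)$, and it is $k$-small above $\delta(\T)$. At most one cofinal branch $b$ satisfies $\Q(\T)\unlhd\M_b^\T$, and it belongs to every transitive model of $\ZFC^-$ containing $\T$ and $\Q(\T)$. An iteration strategy for a plain premouse always chooses this branch.
\end{fact}

\subsection{Definability at the Even Levels}

The following is part of $Q$-theory \cite{KMS83,St95}.

\begin{lemma}\label{l:def}
Let $n$ be even.
\begin{enumerate}[(1)]
\item $\Pi^1_{n+1}$ is closed under the real quantifier $\exists v\in M(u)$.
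\item For each $\Pi^1_{n+1}$ formula $\varphi$ there is a $\Pi^1_n$ formula $\psi$ such that for all reals $u$, $\varphi(u)\leftrightarrow\exists v\in M(u)\,\psi(u,v)$.
\item The relations ``$Q=\Q(R)$'', ``$\T$ is guided'' and ``$N$ is plain and iterable'' are $\Pi^1_{n+1}$ in the codes.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a countable $a$-premouse a \emph{cover} of $a$ if it is $\Pi^1_n$-iterable and minimal non-$k$-small. Then $M_k^\#(a)$ is a cover. Since $k$ is odd, every cover extends $S(a)$, by \cite[Lemma 3.1]{St95}. So $\exists v\in M(u)\,\chi$ holds iff every cover of $u$ contains a real satisfying $\chi$. This gives (1), and the same device shows that being a level of $S(a)$ is $\Pi^1_{n+1}$. The first two assertions of (3) follow.

The Spector--Gandy theorem for odd levels \cite[\S6E]{Mo09} gives (2) with $\Delta^1_{n+1}(u)$ in place of $M(u)$. The two forms agree, because all $\Delta^1_{n+1}(u)$ reals lie in $M(u)$, and by the previous paragraph the $M(u)$-least solution of a $\Pi^1_n(u)$ condition is $\Delta^1_{n+1}(u)$.

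Finally, a plain $N$ is iterable iff every countable putative tree $\T$ on $N$ satisfies one of the following:
\begin{enumerate}[(a)]
\item for some limit $\lambda<\lh(\T)$, $\Q(\T\res\lambda)$ exists and is not an initial segment of $\M_\lambda^\T$;
\item $\T$ has a wellfounded last model;
\item $\T$ has limit length, $\Q(\T)$ exists, and $\Q(\T)\unlhd\M_b^\T$ for a cofinal wellfounded branch $b$.
\end{enumerate}
By Facts \ref{f:stack} and \ref{f:branch}, the $\Q$-structures and the branch lie in $M(u)$ for any code $u$ of $\T$. So (1) applies.
\end{proof}

\section{A Model with Woodin Cardinals from Turing Determinacy}\label{sec:model}

\subsection{Ordinal Definable Sets of Degrees}
The argument of this subsection is that of Kechris and Solovay \cite{KS85}, in the form for mice given in \cite[Lemma 2.3]{MSW}, with a set of degrees in place of their game. Call a set of reals \emph{splitting} if it is Turing invariant and neither contains nor misses a cone.

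\begin{lemma}\label{l:KS}
Assume $\Pi^1_{n+1}$ Turing determinacy. For a cone of reals $x$, $M(x)|\delta_x$ satisfies that there is no $\OD$ splitting set, and hence that $\omega_1$ is measurable in $\HOD$.
\end{lemma}

\begin{proof}
Let $n\geq2$; for $n=1$ the proof is the same with levels of $L[x]$ as the premice. Write $N\sim N'$ if $N$ and $N'$ have the same sets of reals and the same $\OD$ sets of reals in the same order. If $N$ has an $\OD$ splitting set, let $X^N$ be the least one.

An $x$-premouse $N\vDash\ZFC$ is \emph{stable} if $N$, and every model obtained from $N$ by finitely many nested fully backgrounded constructions $L[E](u)$ over Turing increasing reals $u\geq_Tx$, is $k$-small, has no Woodin cardinal, and is $\sim N$. By \cite[Lemmas 2.19 and 2.21]{MSW}, $M(x)|\delta_x$ is stable. An \emph{$x$-witness} is a countable $\Pi^1_n$-iterable $x$-premouse which is stable and has an $\OD$ splitting set, while no proper initial segment has both properties. This is a $\Pi^1_n$ condition.

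Suppose that $N$ and $N'$ are $x$-witnesses and $N$ is iterable. They can be compared by \cite[Corollary 2.15]{MSW}. Having a proper initial segment which is stable with an $\OD$ splitting set is a first order property which pulls back along a branch, also through drops. So neither last model is a proper initial segment of the other. The common last model satisfies $\ZFC$, so neither side drops. Hence $N\sim N'$.

The set
\[ Y=\{u\mid\text{there are }u'\equiv_Tu\text{ and a $u'$-witness $N'$ with }u'\in X^{N'}\} \]
is $\Sigma^1_{n+1}$ and Turing invariant. Let $b$ be the base of a cone which is contained in or disjoint from $Y$. If the first assertion of the lemma fails, then there is an iterable $z$-witness $N$ for some $z\geq_Tb$. Choose $z$ and $N$ with $o(N)$ least.

For $u\in N$ with $u\geq_Tz$, the model $L[E](u)^N$ is iterable, stable and $\sim N$. By the minimality of $o(N)$ it is a $u$-witness. Therefore $X^{N'}=X^N$ for every $u$-witness $N'$. It follows that $X^N$ and $Y$ agree on the reals of $N$ above $z$. So $X^N$ is not splitting in $N$, a contradiction.

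For the second assertion, push the cone filter forward along $u\mapsto\omega_1^u$.
\end{proof}

\subsection{$M_n^\#$ for Odd $n$}

We use the following result. For $n=1$ it is due to Woodin \cite{StW16}.

\begin{thm}[Zhu {\cite[Theorem 1.1]{Zh16}}]\label{t:zhu}
Let $n$ be odd. Suppose that there is an $(\omega_1,\omega_1)$-iterable $M_{n-1}^\#(x)$ for every real $x$, and that $L[N]$ has $n$ Woodin cardinals for some $N\in\HC$. Then there is an $(\omega,\omega_1)$-iterable $M_n^\#$.
\end{thm}

\begin{thm}\label{t:odd}
If $n$ is odd and $\Pi^1_{n+1}$ Turing determinacy holds, then $M_n^\#$ exists and is $\omega_1$-iterable.
\end{thm}

\begin{proof}
In \cite[Theorem 2.25]{MSW}, which generalizes \cite[Theorem 7.7]{St96}, an inner model with $n$ Woodin cardinals is built from a $K^c$-construction in $M(x)$. Determinacy enters that proof only in Case 1, through the measurability of $\omega_1$ in the $\HOD$ of $M(x)|\delta_x$ for a cone of $x$. Lemma \ref{l:KS} supplies this. The Woodin cardinals obtained are countable in $V$, so cutting the model at the largest of them gives an $N$ as in Theorem \ref{t:zhu}. Iterability of $M_k^\#(x)$ for stacks follows from $\PI^1_n$ determinacy \cite[\S1.2]{MSW}.
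\end{proof}

\section{Proving Iterability at the Even Levels}\label{sec:even}

In this section $n\geq2$ is even. We apply Turing determinacy to the set of reals $z$ which compute a premouse whose failure to be iterable is invisible in $M(z)$.

\begin{definition}
A plain premouse $N\in\HC^{M(z)}$ is \emph{$z$-iterable} if every guided putative tree $\T\in\HC^{M(z)}$ on $N$ has the following properties.
\begin{enumerate}[(i)]
\item If $\T$ has a last model, then this model is wellfounded.
\item If $\T$ has limit length and $\Q(\T)$ exists, then $\Q(\T)\unlhd\M_b^\T$ for a cofinal wellfounded branch $b$.
\end{enumerate}
Let $A$ be the set of reals $z$ which compute a code of a plain premouse that is $z$-iterable but not iterable.
\end{definition}

By Lemma \ref{l:def}, $z$-iterability is $\Sigma^1_{n+1}$, and so is $A$. If $u\in M(z)$, then $\HC^{M(u)}\subseteq\HC^{M(z)}$, so a $z$-iterable $N\in\HC^{M(u)}$ is $u$-iterable. In particular $A$ is Turing invariant.

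We shall show that $A$ is cofinal, and hence contains a cone. On the other hand, a core model with weak covering produces reals outside $A$ in every cone.

\subsection{Reflecting $\Pi^1_{n+1}$ Statements}

\begin{lemma}\label{l:refl}
Let $a$ be countable, and let $\varphi$ be a $\Pi^1_{n+1}$ formula which holds of every code of $a$. If $\pi\colon\bar S\to S(a)$ is elementary and $\pi(\bar a)=a$, then $\varphi$ holds of some code of $\bar a$.
\end{lemma}

\begin{proof}
Take $\psi$ from Lemma \ref{l:def}(2). Let $g$ be $\Col(\omega,a)$-generic over $M(a)$, and let $u_g$ be the code of $a$ given by $g$. By Fact \ref{f:stack}, the reals of $M(u_g)$ lie in $M(a)[g]$, hence in $S(a)[g]$. This model is closed under $M_{k-1}^\#$, so it is $\SIGMA^1_n$-correct. Therefore $\exists v\,\psi(u_{\dot g},v)$ is forced over $S(a)$, and hence over $\bar S$.

The levels of $\bar S$ are iterable, so $\bar S\unlhd S(\bar a)$. Let $h$ be $\Col(\omega,\bar a)$-generic over $\bar S$. Then $\bar S[h]$ is also closed under the true $M_{k-1}^\#$. So it contains a real $v$ such that $\psi(u_h,v)$ holds in $V$. By Fact \ref{f:stack}, $\bar S[h]\subseteq M(u_h)$. Thus $\varphi(u_h)$ holds.
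\end{proof}

\subsection{The Set $A$ Contains a Cone}

\begin{lemma}\label{l:cone}
$\Pi^1_{n+1}$ Turing determinacy implies that $A$ contains a cone.
\end{lemma}

\begin{proof}
Otherwise $A$ misses the cone above some real $y$. A plain premouse with code $u$ is then iterable iff it is $(y\oplus u)$-iterable. Hence the set
\[ D=\{R\mid R\text{ is a limit premouse, and }R\unlhd N\text{ for an iterable plain }N\}\]
of countable premice is $\Sigma^1_{n+1}(y)$ in the codes. If $R\in D$, then $\Q(R)$ exists. Lemma \ref{l:refl}, applied to $a=(R,y)$, gives:
\begin{equation}\label{e:refl}
\text{if $R\notin D$, then $\bar R\notin D$ for the preimage $\bar R$ in any hull of $S(R,y)$.}
\end{equation}

Fix $x\geq_Ty$ in the cone of Lemma \ref{l:KS}. We use \eqref{e:refl} to show that the core model exists in $M(x)$. Let $\Omega$ be the least measurable cardinal of $M(x)$. Run the $K^c$-construction of \cite{St96} in $M(x)$ up to $\Omega$, stopping if a level is not $n$-small. Call a countable premouse of $M(x)$ \emph{realizable} if it embeds there into an initial segment of a level. We need two standard facts.
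\begin{enumerate}[(a)]
\item In $M(x)$, every countable putative tree on a realizable premouse has a maximal branch with a realizable model, or a realizable last model \cite[\S9]{St96}.
\item Let $P\in M(x)|\delta_x$ have realizable countable hulls. Suppose that $P$ is sound above and projects to a cutpoint $\eta$, and that its proper initial segments are $k$-small above $\eta$. Then $P$ is fully iterable above $\eta$ in $M(x)|\delta_x$, since this model is closed under $M_{k-1}^\#$ (compare \cite[\S2.5]{MSW}). So if $\Q(P|\eta)$ exists, then one of $P$ and $\Q(P|\eta)$ is an initial segment of the other.
\end{enumerate}

\begin{claim}\label{c:1}
Every realizable plain premouse $N$ is iterable.
\end{claim}
\begin{proof}
By the choice of $y$ it suffices to see that $N$ is $x$-iterable. Let $\T\in\HC^{M(x)}$ be a guided putative tree on $N$. Suppose $b$ is a maximal branch with a realizable model, and let $\lambda=\sup b$. If $\Q(\T\res\lambda)$ exists, then it equals $\Q(b,\T\res\lambda)$ by (b). If $\lambda<\lh(\T)$, this gives $b=[0,\lambda)_T$, contrary to maximality. So $b$ is cofinal. Now (a) yields (i) and (ii).
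\end{proof}

\begin{claim}\label{c:2}
Let $R\in M(x)|\delta_x$ be a limit premouse such that in $M(x)$ club many countable hulls of $R$ have a realizable $n$-small $\Q$-structure. Then $\Q(R)$ exists. If $R$ has no Woodin cardinal, then $R\in D$.
\end{claim}
\begin{proof}
If $R$ has no Woodin cardinal, then these $\Q$-structures are plain. By Claim \ref{c:1}, club many hulls of $R$ are in $D$. Since $S(R,y)\in M(x)$, \eqref{e:refl} gives $R\in D$.

If $R$ has a Woodin cardinal, then the $\Q$-structure of a hull $\bar R$ is $(k-1)$-small above $o(\bar R)$, so it is an initial segment of $M_{k-1}^\#(\bar R)$. Taking a hull which contains $M_{k-1}^\#(R)$, we see that $\Q(R)$ exists.
\end{proof}

\begin{claim}\label{c:3}
Let $\delta$ be the least Woodin cardinal of a level $\N$ of the construction, or of $\N=K^c$. Then $\Q(\N|\delta)$ exists.
\end{claim}
\begin{proof}
Let $R=\N|\delta$, and suppose that $\delta$ is Woodin in $M(R)$. The extenders which generate the axioms of the extender algebra of $R$ come from background certificates, and these fix $y$. So $y$ satisfies the axioms, and it is generic over $M(R)$ for a $\delta$-c.c.\ forcing.

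Thus $\delta$ is regular in $M(R)[y]$, which contains $S(R,y)$. Take there $X\prec S(R,y)$ with $X\cap\delta=\bar\delta<\delta$. As $R\notin D$, \eqref{e:refl} gives $R|\bar\delta\notin D$. But $R|\bar\delta$ has no Woodin cardinal, and it has a $\Q$-structure which is an initial segment of $R$. So $R|\bar\delta\in D$ by Claim \ref{c:2}, a contradiction.
\end{proof}

The reflection argument of \cite[\S2]{St96}, which passes from realizable branches to full iterability, needs a smallness hypothesis only to find $\Q$-structures for common part models $R$ as in Claim \ref{c:2}. So that claim gives the iterability used in the construction, which therefore does not break down at an $n$-small level.

\begin{claim}
All levels are $n$-small, and $K^c$ has no Woodin cardinal.
\end{claim}
\begin{proof}
Suppose $\N$ is the first level which is not $n$-small, and let $\delta$ be its least Woodin cardinal. The $\delta$-core of $\N$ is not $k$-small above $\delta$. By (b) and Claim \ref{c:3}, it has $\Q(\N|\delta)$ as a proper initial segment. This is impossible, as $\delta$ is Woodin in it.

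So $K^c$ is $n$-small. Suppose it has Woodin cardinals, the least being $\delta$ and the largest $\delta'$. Above $\delta'$ it is $k$-small, iterable and universal, so $\Q(K^c|\delta')$ does not exist; this is Case 2.2 in the proof of \cite[Theorem 2.25]{MSW}. By Claim \ref{c:3}, $\delta<\delta'$. The model $M(K^c|\delta')$ contains $\Q(K^c|\delta)$ by Fact \ref{f:stack}, and it adds no bounded subsets of $\delta'$. So $\delta$ is not Woodin in $K^c$, a contradiction.
\end{proof}

By Claim \ref{c:2}, $K^c|\mu\in D$ for all limit cardinals $\mu<\Omega$ of $K^c$. By Facts \ref{f:stack} and \ref{f:branch}, $K^c$ is therefore fully iterable via guided trees in $M(x)$ and in its small generic extensions. We are now in Case 1 of the proof of \cite[Theorem 2.25]{MSW}. The core model $K$ exists in $M(x)$ below $\Omega$, is unchanged by small forcing, and computes the successor of $\alpha=\aleph_\omega^{M(x)}$ correctly.

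Let $g$ be $\Col(\omega,\alpha)$-generic over $M(x)$. Then $M(x)[g]=M(x')$ for a real $x'\geq_Tx$. In $M(x')|\delta_{x'}$ we have $K\subseteq\HOD$ and $\omega_1=(\alpha^+)^K$. This contradicts Lemma \ref{l:KS}.
\end{proof}

\subsection{Making Use of Weak Covering}

We use the core model dichotomy in the following form; see \cite{St96,JS13,MSS97,MS95} and \cite[\S\S3.5, 3.6]{MSW}.

\begin{fact}\label{f:K}
Suppose that $M_k^\#(a)$ exists and is fully iterable for every set $a$, and that there is no iterable $M_n^\#$. Then $K$ exists, is $n$-small, has no Woodin cardinal, is fully iterable in all set generic extensions, and computes successors of singular cardinals correctly.
\end{fact}

\begin{lemma}\label{l:cover}
Under the hypotheses of Fact \ref{f:K}, $A$ contains no cone.
\end{lemma}

\begin{proof}
Suppose $A$ contains the cone above $\tau$. This $\Pi^1_{n+2}$ statement persists to set generic extensions. Indeed, a counterexample would reflect to a generic extension of a countable hull of $V$, and such a model is $\SIGMA^1_{n+1}$-correct by Fact \ref{f:corr}. Closure under $M_k^\#$ persists as well. So after collapsing a singular cardinal $\gamma$ we may assume $\omega_1=(\gamma^+)^K$.

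The first step is a short form of the almost disjoint coding in \cite[\S3.6]{MSW}; compare also \cite[\S3]{SW26}.

\begin{claim}
There is a real $z\geq_T\tau$ such that for $\xi=\omega_1^{M(z)}$ we have $K\|\xi\prec K|\omega_1$ and $K\|\xi\in M(z)$.
\end{claim}
\begin{proof}
Let $(\zeta_i\mid i<\omega_1)$ enumerate the club of $\zeta$ with $K\|\zeta\prec K|\omega_1$. Choose $B\subseteq\omega_1$ such that $B\cap\omega$ computes $\tau$ and a code of $K\|\zeta_0$, and $B\cap[\zeta_i,\zeta_i+\omega)$ codes $K\|\zeta_{i+1}$. Put $B_\zeta=(\zeta,B\cap\zeta)$.

A countable hull of $M_k^\#(B_{\omega_1})$ shows that some countable $\xi$ is uncountable in $M(B_\xi)$. Take the least such $\xi$. By Fact \ref{f:stack}, $\xi=\omega_1^{M(B_\xi)}$. By the choice of $B$, $\xi$ is a limit of ordinals $\zeta_i$, and $K\|\xi\in L[B\cap\xi]$.

For $\omega\le\zeta<\xi$ let $r_\zeta$ be the first real of $S(B_\zeta)$ coding a wellorder of type $\zeta$. Let $r_\zeta^*\subseteq\omega$ code the set of its finite initial segments. These sets form an almost disjoint sequence in $M(B_\xi)$. Almost disjoint forcing over $M(B_\xi)$ adds $z_0\subseteq\omega$ such that for $\omega\le\zeta<\xi$,
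\[ \zeta\in B\iff z_0\cap r_\zeta^*\text{ is finite}. \]
Let $z=z_0\oplus(B\cap\omega)$. The forcing is c.c.c.\ and $S(z)\in M(B_\xi)[z_0]$, so $\omega_1^{M(z)}\le\xi$. By Fact \ref{f:stack}, $M(z)$ recovers $B_\zeta$ and $r_\zeta$ by recursion on $\zeta$. Hence $\omega_1^{M(z)}=\xi$ and $B\cap\xi\in M(z)$.
\end{proof}

Let $P=K\|\xi$. This premouse is plain and fully iterable, and it has a largest cardinal. Let $N$ witness $z\in A$. Compare $N$ and $P$ by least disagreement inside $M(z)$, building guided trees $\T$ on $N$ and $\U$ on $P$.

At a limit stage $\lambda\le\xi$ let $R$ be the common part. The strategy of $P$ gives an iterate extending $R$, so $\Q(R)$ exists. By Facts \ref{f:stack} and \ref{f:branch}, $M(z)$ finds $\Q(R)$ and the correct branch of $\U$. At stages below $\xi$ the tree $\T$ is countable in $M(z)$, and it can be continued because $N$ is $z$-iterable.

\begin{claim}
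The comparison ends before stage $\xi$.
\end{claim}
\begin{proof}
Otherwise the common part $R$ at stage $\xi$ is a limit premouse of height $\xi$. In $M(z)$ take a countable transitive $H$ and an elementary map from $H$ into a large level, with critical point $\alpha$ and with $\T$ and $\Q(R)$ in its range. Their preimages are $\T\res\alpha$ and $\Q(\T\res\alpha)$. So $[0,\alpha)_T\in H$ by Fact \ref{f:branch}. By elementarity, $\T$ has a cofinal branch in $M(z)$. Since $N$ is countable there, some ordinal below $\xi$ is sent to an ordinal $\geq\xi$ along this branch.

If the same happened along the main branch of $\U$, the usual reflection at the regular cardinal $\xi$ would give compatible extenders used on the two sides, as in the proof of \cite[Theorem 3.11]{St10}. So it does not happen. Then this branch does not drop, since a drop would be to a model countable in $M(z)$, and its last model has height $\xi$. That model is therefore $R$. But it has a largest cardinal, because $P$ does. This is a contradiction.
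\end{proof}

Let $N'$ and $P'$ be the last models. Then $N'$ is countable in $M(z)$, so it cannot have a nondropping iterate of $P$ as an initial segment. Hence $N'\unlhd P'$, and the branch from $N$ to $N'$ does not drop. Pulling back the strategy of $P'$ shows that $N$ is iterable. This contradicts the choice of $N$.
\end{proof}

\subsection{$M_n^\#$ for Even $n$}

\begin{thm}\label{t:even}
If $\Pi^1_{n+1}$ Turing determinacy and $(\dagger)_n$ hold, then $M_n^\#$ exists and is $\omega_1$-iterable.
\end{thm}

\begin{proof}
By Lemma \ref{l:cone}, $A$ contains the cone above some $\tau$. Let $U$ be a model as in $(\dagger)_n$ with $\tau\in U$. By correctness, $U$ also satisfies that $A$ contains this cone. By Lemma \ref{l:cover} applied in $U$, there is a premouse $N$ which is an iterable $M_n^\#$ in $U$.

The $\Q$-structure for a tree $\T$ on $M_n^\#$ is an initial segment of $M_k^\#(\M(\T))$. So $N$ is iterable iff every countable putative tree which follows these structures has a wellfounded last model, or a cofinal wellfounded branch which follows them. The graph of $M_k^\#$ is $\Pi^1_{n+1}$, so this statement is $\Pi^1_{n+2}$. Hence it holds in $V$.
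\end{proof}

\subsection{The Boldface Hypothesis}

\begin{lemma}\label{l:thin}
$\PI^1_{n+1}$ Turing determinacy implies $(*)_n$, and hence $(\dagger)_n$.
\end{lemma}

\begin{proof}
By \cite[Lemma 3.15]{MSW} and the remark following it, $(*)_n$ holds if $\SIGMA^1_{n+2}$ has the perfect set property. Under $\PI^1_n$ determinacy, $\PI^1_{n+1}$ has the scale and uniformization properties \cite[\S6C]{Mo09}. So it is enough to refute the existence of an uncountable $\PI^1_{n+1}$ set $C\subseteq{}^\omega2$ without a perfect subset.

Let $(\phi_j)$ be a $\PI^1_{n+1}$-scale on $C$, and put
\[\sigma_j(w)=(\phi_0(w),w(0),\dots,\phi_j(w),w(j)).\]
For every nonempty $E\subseteq C$ there are $j$ and $w\in E$ such that no other member of $E$ has the value $\sigma_j(w)$. Otherwise a splitting construction and the limit property of scales would give a perfect subset of $C$. Let $s(E)$ be the $w$ for which first $j$ and then $\sigma_j(w)$ is least.

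For a real $z$ consider those $w\in C$ which are recursive in the jump $z'$ but not in $z$. Let $E_z$ consist of those among them with least $\phi_0(w)$. Then $E_z$ depends only on the degree of $z$. It is nonempty for cofinally many $z$: given $x$, pick $w\in C$ with $w\not\le_Tx$, and use the Posner--Robinson theorem \cite{PR81} to find $z\geq_Tx$ with $w\oplus z\equiv_Tz'$.

The relation ``$E_z\neq\emptyset$ and $s(E_z)(i)=l$'' is $\PI^1_{n+1}$. This is because quantifiers over reals recursive in $z'$ are number quantifiers, and comparisons of norms with a member of $C$ are uniformly $\boldsymbol\Delta^1_{n+1}$. By Turing determinacy, $s(E_z)$ is defined and constant on a cone. This is absurd, as $s(E_z)\not\le_Tz$.
\end{proof}

\section{$0^\#$ in Second-Order Arithmetic}\label{sec:Z2}

\begin{thm}\label{thm:Z2}
Second-order arithmetic proves that $\Pi^1_1$ Turing determinacy implies the existence of $0^\#$.
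\end{thm}

Here $0^\#$ is a wellfounded remarkable Ehrenfeucht--Mostowski set for $L$; see \cite[Theorem 3.1]{Man26} for other formulations in this setting. Like Harrington, we use Steel's forcing with tagged trees \cite{St78}. Harrington uses it to find cardinals of $L$. We use it to find indiscernibles directly. The new step is Lemma \ref{l:shift}, which turns a name for an ordinal $\gamma$ into a name for a larger ordinal without changing what has been decided about the generic real.

\subsection{Harrington's Set of Degrees}
Let $H$ be the set of reals $z$ which compute, for every infinite $\alpha<\omega_1^z$, the elementary diagram of a structure $(\omega,E)\cong(L_\alpha,\in)$. This set is Turing invariant. It is $\Sigma^1_1$, since its definition says that every infinite $z$-recursive linear order either has a descending sequence or carries a constructible hierarchy isomorphic to a structure with $z$-recursive elementary diagram.

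It is also cofinal \cite{Ha78,Sa99}. Given $x$, the reals which compute all reals hyperarithmetic in $x$ form a nonempty $\Sigma^1_1(x)$ set. By Gandy's basis theorem this set has a member $z$ with $\omega_1^z=\omega_1^x$, and then $z\in H$.

It therefore suffices to prove that $0^\#$ exists if $H$ contains a cone. This implication is $\Pi^1_4$, and choice is conservative over second-order arithmetic for such sentences \cite[\S VII.6]{Si09}. So we may work in $\ZFC^-$, including Collection, with the axiom that every set is countable. Fix the base $\tau$ of a cone contained in $H$.

\subsection{Tagged Trees}
Let $\theta$ be a limit ordinal. A \emph{$\theta$-tagging} is a map $h\colon\omega^{<\omega}\to\theta\cup\{\infty\}$ with $h(\emptyset)=\infty$ such that whenever $s$ is a child of $t$,
\[ h(s)<h(t)\quad\text{or}\quad h(s)=h(t)\in\{0,\infty\}. \]
Let $\PP_\theta$ be the set of restrictions of $\theta$-taggings to finite nonempty subtrees, with $q\le p$ iff $q\supseteq p$. The taggings form a Polish space whose basic open sets are given by these conditions. For a Borel property $\Phi$, write $p\Vdash_\theta\Phi$ if $\Phi$ holds for comeager many $h\supseteq p$.

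Let $g_h$ be the tree $\{s\mid h(s)\neq0\}$. For comeager many $h$, every $\alpha<\theta$ occurs as a tag and every node has children with all smaller tags. A node with infinite tag $\alpha<\theta$ then has rank $\alpha$ in $g_h$. So $\omega_1^{\tau\oplus g_h}\geq\theta$.

Given an index $e$, we regard $\{e\}^{\tau\oplus g_h}$ as a partial assignment of truth values to $\in$-sentences with constants from $\omega$. A condition $p$ \emph{computes} such a value if the computation halts and consults $g_h$ only on $\dom(p)$. This depends only on $\dom(p)$ and $p^{-1}(0)$. Write $i\prec j$ if the sentence ``$j$ is an ordinal and $i\in j$'' receives the value true. Define by recursion on $\alpha$:
\[ |j|\geq\alpha\iff\forall\beta<\alpha\ \exists i\ (i\prec j\text{ and }|i|\geq\beta). \]
Let $|j|=\alpha$ mean that $|j|\geq\alpha$ holds and $|j|\geq\alpha+1$ fails. These are Borel properties of $h$. We suppress their dependence on $e$.

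For a finite set $Z$ of nodes and $s\in Z$, let $\hgt_Z(s)$ be the largest value of $\lh(t)-\lh(s)$ for $s\subseteq t\in Z$. Let $p^\gamma$ be the result of replacing all tags $\geq\gamma$ in $p$ by $\infty$. The next lemma is Steel's retagging lemma.

\begin{lemma}\label{l:retag}
Let $\alpha<\gamma\le\theta$, where $\gamma$ and $\theta$ are $\varepsilon$-numbers. Let $\Phi$ be $|j|\geq\alpha$ or $|j|=\alpha$. Then for $p\in\PP_\theta$, $p\Vdash_\theta\Phi$ iff $p^\gamma\Vdash_\gamma\Phi$.
\end{lemma}

\begin{proof}
For $1\le\mu<\gamma$, write $p\approx_\mu p'$ if $p$ and $p'$ have the same domain and $p^{\omega\mu}=(p')^{\omega\mu}$. Suppose $p\approx_\mu p'$, $1\le\nu<\mu$ and $q\le p$. Let $Z$ be the set of nodes in $\dom(q)\setminus\dom(p)$ with tag $\geq\omega\nu$. Extend $p'$ by giving each $s\in Z$ the tag $\omega\nu+\hgt_Z(s)$, and each other new node its tag in $q$. This gives a condition $q'\le p'$ with $q'\approx_\nu q$ whose new tags are below $\gamma$.

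Now $p$ forces $|j|\geq\alpha$ iff for all $\beta<\alpha$ and $q\le p$ there are $r\le q$ and $i$ such that $r$ computes $i\prec j$ and forces $|i|\geq\beta$. Apply the previous paragraph twice, once in each direction. By induction on $\alpha$, conditions $p\in\PP_\theta$ and $p'\in\PP_\gamma$ with $p\approx_{1+2\cdot\alpha}p'$ agree on whether $|j|\geq\alpha$ is forced. One more application handles negations. Since $p\approx_\mu p^\gamma$ for all $\mu<\gamma$, the lemma follows.
\end{proof}

Call $(p,j)$ \emph{large} if $p\Vdash_\theta|j|\geq\alpha$ whenever $\theta$ is an $\varepsilon$-number, $p\in\PP_\theta$ and $\alpha<\theta$. Let $C$ be a closed unbounded class of $\varepsilon$-numbers $\gamma$ with the following properties, for all $e$ and $j$.
\begin{enumerate}[(C1)]
\item If $p\in\PP_\gamma$ and $p\Vdash_\gamma|j|\geq\alpha$ for all $\alpha<\gamma$, then $(p,j)$ is large.
\item If $(p,j)$ is large, then the ordinal tags $\geq\gamma$ in $p$ can be replaced by nonzero ordinals below $\gamma$, the other tags being kept, so that the result is a condition $\bar p$ with $(\bar p,j)$ large.
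\end{enumerate}
Such a class exists by Replacement. For (C1), close under the function giving the least $\alpha$ which witnesses that $(p,j)$ is not large. For (C2), close under the function which bounds the tags of some large completion of a partially tagged finite tree by nonzero ordinals, if there is one.

By (C1) and Lemma \ref{l:retag}, for $\gamma\le\theta$ in $C$ and $p\in\PP_\theta$,
\begin{equation}\label{e:large}
p\Vdash_\theta|j|\geq\gamma\iff(p^\gamma,j)\text{ is large}.
\end{equation}

\subsection{Shifting a Name}

\begin{lemma}\label{l:shift}
Let $\gamma<\gamma'<\theta$ be in $C$, and let $p\in\PP_\theta$ have no tags in $[\gamma,\gamma'+\omega)$. Suppose $q\le p$ and $q\Vdash_\theta|j|=\gamma$. Then there is $q'\le p$ with no tags in $[\gamma,\gamma')$ such that $(q')^\gamma=q^\gamma$ and $q'\Vdash_\theta|j|=\gamma'$.
\end{lemma}

\begin{proof}
Let $Z=\{s\in\dom(q)\setminus\dom(p)\mid q(s)\geq\gamma\}$. Put $q'(s)=\gamma'+\hgt_Z(s)$ for $s\in Z$, and $q'(s)=q(s)$ elsewhere. A node of $\dom(p)$ with a child in $Z$ has tag $\geq\gamma'+\omega$, so $q'$ is a condition extending $p$. We have $(q')^{\gamma'}=(q')^\gamma=q^\gamma$. So $q'\Vdash_\theta|j|\geq\gamma'$, by \eqref{e:large} at $\gamma$ and at $\gamma'$.

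Suppose $q'$ does not force $|j|=\gamma'$. Then there are $r'\le q'$ and $i$ such that $r'$ computes $i\prec j$ and forces $|i|\geq\gamma'$. By \eqref{e:large}, $((r')^{\gamma'},i)$ is large. Apply (C2) at $\gamma$ to get $\bar r\in\PP_\gamma$ with $(\bar r,i)$ large. This condition has the same domain and the same zeros as $r'$, and $\bar r(s)=\infty$ iff $r'(s)\geq\gamma'$. As $q'$ has no tags in $[\gamma,\gamma')$, we have $\bar r\le q^\gamma$.

Let $Y=\{s\in\dom(\bar r)\setminus\dom(q)\mid\bar r(s)=\infty\}$, and define $r$ on $\dom(\bar r)$ by
\[ r(s)=\begin{cases} q(s)&\text{if }s\in\dom(q),\\ \gamma+\hgt_Y(s)&\text{if }s\in Y,\\ \bar r(s)&\text{otherwise.}\end{cases} \]
To see that $r$ is a condition, the only case needing an argument is that of $s\in Y$ with parent $t\in\dom(q)$. We must show $q(t)>\gamma+\hgt_Y(s)$. Here $q(t)\geq\gamma$. If $t\in\dom(p)$, then $q(t)\geq\gamma'+\omega$, which suffices. Otherwise $t\in Z$, and since $r'$ is a condition,
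\[ \gamma'+\hgt_Z(t)=r'(t)>r'(s)\geq\gamma'+\hgt_Y(s). \]
Therefore $q(t)\geq\gamma+\hgt_Z(t)>\gamma+\hgt_Y(s)$.

So $r\le q$ and $r^\gamma=\bar r$. By \eqref{e:large}, $r\Vdash_\theta|i|\geq\gamma$. Moreover $r$ computes $i\prec j$, because $r'$ does. Thus $r\Vdash_\theta|j|\geq\gamma+1$, contradicting $q\Vdash_\theta|j|=\gamma$.
\end{proof}

\subsection{Indiscernibles}

\begin{lemma}\label{l:ind}
Let $\beta$ be a limit point of $C$. There is $\xi<\beta$ such that any two increasing tuples of the same length from $C\cap(\xi,\beta)$ satisfy the same formulas in $L_\beta$, allowing ordinal parameters below both tuples.
\end{lemma}

\begin{proof}
Let $\theta\in C$ be above $\beta$. For comeager many $\theta$-taggings $h$, the real $\tau\oplus g_h\in H$ computes the elementary diagram of a copy of $L_\beta$. By the Baire category theorem there are $e$ and $p_0\in\PP_\theta$ such that $p_0$ forces $\{e\}^{\tau\oplus g_h}$ to be such a diagram. In that copy, an ordinal $j$ represents $\alpha$ iff $|j|=\alpha$. So for each $\alpha<\beta$, the conditions forcing some particular $j$ to represent $\alpha$ are dense below $p_0$.

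Let $\xi<\beta$ bound the tags of $p_0$ below $\beta$. Suppose $\gamma<\gamma'<c_1<\dots<c_l$ lie in $C\cap(\xi,\beta)$, and $\vec a$ is a tuple of ordinals below $\gamma$. We show that
\begin{equation}\label{e:move}
L_\beta\vDash\varphi(\vec a,\gamma,\vec c\,)\iff L_\beta\vDash\varphi(\vec a,\gamma',\vec c\,).
\end{equation}

First we name $\vec c$, from the top down. Extend $p_0$ to force $|j_l|=\gamma$ for some $j_l$, and apply Lemma \ref{l:shift} to $\gamma<c_l$. This gives $p_1\le p_0$ which forces $|j_l|=c_l$ and has no tags in $[\gamma,c_l)$. Since $c_{l-1}+\omega<c_l$, we can repeat this. After $l$ steps we have $p\le p_0$ which forces $\vec\jmath$ to represent $\vec c$ and has no tags in $[\gamma,\gamma'+\omega)$.

Next choose $q\le p$, $\vec\imath$ and $j$ such that $q$ forces $\vec\imath$ to represent $\vec a$ and $j$ to represent $\gamma$. We may assume that $q$ computes that these are ordinals, and that it computes the truth value of $\varphi(\vec\imath,j,\vec\jmath\,)$. Take $q'\le p$ from Lemma \ref{l:shift}. As $(q')^\gamma=q^\gamma$, it computes the same values, and by Lemma \ref{l:retag} it still forces $\vec\imath$ to represent $\vec a$. But it forces $j$ to represent $\gamma'$. Considering generic taggings extending $q$ and $q'$, we get \eqref{e:move}.

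Since $C$ is unbounded in $\beta$, any two tuples can be moved to a common higher tuple by repeated use of \eqref{e:move}, starting with the last coordinate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z2}]
Some single $\xi$ works in Lemma \ref{l:ind} for unboundedly many $\beta$. Otherwise each $\xi$ works only below some bound, and a limit point of $C$ closed under these bounds contradicts the lemma. Fix such a $\xi$ and let $I=C\setminus(\xi+1)$.

For $\gamma_1<\dots<\gamma_{l+1}$ in $I$ and ordinals $\vec a<\gamma_1$, the statement
\[ L_{\gamma_{l+1}}\vDash\varphi(\vec a,\gamma_1,\dots,\gamma_l) \]
is expressible in every sufficiently large $L_\beta$. So its truth value does not depend on the choice of $\gamma_1,\dots,\gamma_{l+1}$ above $\vec a$. The case $l=0$ shows that the models $L_\gamma$, $\gamma\in I$, form an elementary chain with union $L$. Thus $I$ is a closed unbounded class of indiscernibles for $L$, also over smaller parameters. The formulas for which the displayed statement holds with $\vec a$ empty form a remarkable Ehrenfeucht--Mostowski set. It is wellfounded because $I$ is unbounded. Hence $0^\#$ exists.
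\end{proof}

\section{Conclusion}\label{sec:concl}

We return to $\ZFC$ and drop the standing assumption on $M_{n-1}^\#$.

\begin{thm}\label{thm:main}
Let $n\geq1$. Assume $\PI^1_n$ Turing determinacy and $\Pi^1_{n+1}$ Turing determinacy. If $n$ is even, assume $(\dagger)_n$. Then $M_n^\#$ exists and is $\omega_1$-iterable.
\end{thm}

\begin{cor}\label{cor:main}
For every $n\geq0$ the following are equivalent.
\begin{enumerate}[(1)]
\item $\PI^1_{n+1}$ Turing determinacy.
\item $\PI^1_{n+1}$ determinacy.
\item There is an $\omega_1$-iterable $M_n^\#(x)$ for every real $x$.
\end{enumerate}
\end{cor}

\begin{proof}[Proof of both statements]
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are known \cite{Ma70,Ne02,Ma68}, and so is $(1)\Rightarrow(3)$ for $n=0$ \cite{Ha78}. Let $n\geq1$ and assume the corollary for $n-1$. Then $\PI^1_n$ Turing determinacy gives the standing assumption of Sections \ref{sec:intro}--\ref{sec:even}. The theorem for $n$ follows from Theorems \ref{t:odd} and \ref{t:even}. Relativizing it to each real, and using Lemma \ref{l:thin} if $n$ is even, we obtain $(1)\Rightarrow(3)$ for $n$.
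\end{proof}

\subsection{Applications}
Combining Corollary \ref{cor:main} with Neeman's theorem \cite{Ne02} weakens the hypothesis of the Determinacy Transfer Theorem of \cite{MSW}.

\begin{cor}
For $n\geq1$, $\PI^1_{n+1}$ Turing determinacy implies the determinacy of all sets in $\Game^{(n)}({<}\omega^2\text{-}\PI^1_1)$.
\end{cor}

Martin's derivation of determinacy from $0^\#$ can be carried out in second-order arithmetic \cite[Theorem 3.1]{Man26}. So Theorem \ref{thm:Z2} has the following consequence.

\begin{cor}
Over second-order arithmetic, $\Pi^1_1$ Turing determinacy, $\Pi^1_1$ determinacy, ${<}\omega^2\text{-}\Pi^1_1$ determinacy and the existence of $0^\#$ are equivalent.
\end{cor}

\subsection{Open problems}
The proof of Theorem \ref{t:even} uses $(\dagger)_n$ for a single real, the base of a cone contained in $A$. We do not know whether this use can be avoided.

\begin{namedthm}{Question}
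Let $n\geq2$ be even. Does Theorem \ref{thm:main} hold without $(\dagger)_n$?
\end{namedthm}

A positive answer would prove the remaining cases of the conjecture in \cite{MSW}. Theorem \ref{thm:Z2} answers the corresponding question for $n=0$, but we do not see how to lift its proof.

\end{document}
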